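\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\epsilon}
\def\1{\mathbf{1}}
\def\VV{\mathcal{V}}
\def\KK{\mathcal{K}}
\def\loss{\mathrm{loss}}
\def\piv{\mathrm{piv}}
\def\la{\langle}
\def\ra{\rangle}

\title{Anchored expansion for finitary factors\\ and for the vacant set of random interlacements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In supercritical Bernoulli percolation on a nonamenable transitive graph, finite clusters have exponential volume tails and infinite clusters have anchored expansion. Pete and Tim\'ar showed that both statements can fail for finite-energy invariant percolations, and left open what happens in the standard dependent models. We prove both statements, on every nonamenable unimodular transitive graph, for every percolating finite-energy process that is finitely dependent or a finitary factor of iid. No monotonicity and no bound on the coding radius is assumed, while the word ``finitary'' cannot be dropped. We also prove both statements in the entire supercritical phase of the vacant set of random interlacements, which has non-summable correlations and does not have finite energy.
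\end{abstract}

\section{Introduction}

This paper shows that the following question, whose answer is known to be negative in general, has a positive answer for a wide range of dependent percolations. The definitions are given after the question; see \cite{LP} for background.

\begin{question}[Hermon and Hutchcroft, Question 5.5 in \cite{HH}]\label{q}
Take an ergodic invariant percolation on a nonamenable unimodular transitive graph, and flip each edge independently with a small probability. Suppose that the result has infinite clusters.
\begin{enumerate}
\item[{\bf (A)}] Do all infinite clusters have anchored expansion almost surely?
\item[{\bf (B)}] Does the cluster $C$ of the origin satisfy $\P(n\le |C|<\infty)\le c^{-1}e^{-cn}$ for some $c>0$ and all $n$?
\end{enumerate}
\end{question}

Throughout, $G=(V,E)$ is a connected $d$-regular graph with origin $o$. It is {\it nonamenable}: the edge boundary of a finite set of vertices is at least a fixed positive multiple of its size. We fix a closed unimodular transitive group of automorphisms of $G$, and {\it invariance} refers to this group. Any Cayley graph of a nonamenable group is an example. An infinite connected graph has {\it anchored expansion} if the above isoperimetric inequality holds for the finite connected sets containing some fixed vertex. By a theorem of Vir\'ag \cite{Virag}, random walk on such a graph, if its degrees are bounded, has positive speed and return probabilities $O(\exp(-cn^{1/3}))$.

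We treat bond and site percolation together, and call the edges or the vertices, respectively, {\it elements}. A percolation {\it percolates} if it has an infinite cluster with positive probability. It is {\it $\eps$-insertion tolerant} if each element is open with conditional probability at least $\eps$ given all the others, and {\it uniformly insertion tolerant} if this holds for some $\eps>0$. This is one half of the uniform finite energy condition.

Property (A) for Bernoulli percolation was a question of Benjamini, Lyons and Schramm \cite{BLS}. Pete showed that it follows from (B) \cite{CPP,Pet}, and Hermon and Hutchcroft \cite{HH} proved (B) for all $p>p_c$. Both results now have optimal versions on all transitive graphs \cite{DERST,DLRSV}, again for independent percolation. Pete and Tim\'ar \cite{PT} answered Question~\ref{q} negatively on the 4-regular tree. They left open what happens in the standard invariant models, among which they list random cluster measures, random interlacements and factors of iid.

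A percolation is {\it finitely dependent} if, for some $R$, its restrictions to any two sets at distance more than $R$ are independent. A {\it factor of iid} is a measurable equivariant function of iid labels. It is {\it finitary} if, almost surely, the state of each element is determined by the labels in some finite ball. We call an invariant percolation $\omega$ {\it locally exhaustible} if, for every $\gamma>0$, it has an invariant coupling with a finitely dependent $\sigma\subset\omega$ such that $\P(e\in\omega\setminus\sigma)\le\gamma$ for all elements $e$. Finitary factors are locally exhaustible: take for $\sigma$ the elements that are certified to be open by the labels within a large distance $r$.

\begin{theorem}\label{t.fin}
Let $\omega$ be a uniformly insertion tolerant invariant percolation on $G$ that percolates. If $\omega$ is locally exhaustible, in particular if it is finitely dependent or a finitary factor of iid, then it satisfies {\rm (A)} and {\rm (B)}.
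\end{theorem}

There is no correlation inequality or rate of mixing among the hypotheses, and the conclusion concerns $\omega$ itself, with no sprinkling. Only the open elements need finite certificates. Thus the theorem also applies to the free random cluster measures with $q\ge1$, which the construction of \cite{HJL} presents as increasing limits of factors of bounded range. For general factors of iid the conclusion is false.

\begin{proposition}\label{p.counter}
There is a positively associated factor of iid bond percolation on $G$ that, after any small enough independent noise, percolates and satisfies neither {\rm (A)} nor {\rm (B)}.
\end{proposition}

Our second theorem is about random interlacements, the Poisson process of doubly infinite random walk trajectories introduced by Sznitman \cite{Sz} and extended to transient graphs by Teixeira \cite{Tei}. The {\it vacant set} $\VV^u$ consists of the vertices that no trajectory visits when the intensity is $u$. Its percolation threshold $u_*$ is finite \cite{Tei} and positive \cite[Theorem 3.2]{BLS} on $G$. The occupied set has no finite components, so $\VV^u$ is not insertion tolerant. On trees the vacant cluster has the law of a Bernoulli cluster \cite{Tei}. On $\mathbb{Z}^d$ the whole supercritical phase has been reached through renormalization, in \cite{DGRST} and then without sprinkling in \cite{GRS}. Neither approach is available on a general nonamenable graph.

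\begin{theorem}\label{t.ri}
The vacant set $\VV^u$ on $G$ satisfies {\rm (A)} and {\rm (B)} for every $u>0$ at which it percolates, hence for all $0<u<u_*$. The probability that $o$ is in an infinite cluster of $\VV^u$ is a real analytic function of $u\in(0,u_*)$.
\end{theorem}

Both proofs begin by showing that the cost of disconnecting a fixed set from infinity is exponential in its size. Nonamenability then forces every large connected set containing $o$ to come near the infinite clusters at many places. With insertion tolerance, this is enough. The way we count such near misses in Lemma~\ref{l.findep} is adapted from Hutchcroft \cite{Hut}; see also the cluster repulsion of \cite{Pet}, and the use of thinning and sprinkling in \cite{DLRSV}.

For the vacant set we follow the plan of \cite{HH}: we bound a truncated exponential moment by comparing pivotal events with a martingale, after excluding skinny clusters. Two new difficulties appear. A bottleneck of the cluster may be hidden from the random walk, and a few trajectories may run along the entire boundary of the cluster. They are dealt with in Lemmas~\ref{l.loss} and~\ref{l.late}. We do not treat nonunimodular graphs.

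\medskip
We write $B(x,r)$ for balls, $v_r=|B(o,r)|$, and $S^{+r}$ for the set of vertices within distance $r$ of $S$. The transition operator of simple random walk is $\mathsf P$, its norm on $\ell^2(V)$ is $\rho<1$, and $g=1/(1-\rho)$. In site percolation, $C=\emptyset$ if $o$ is closed. Given independent uniform labels $U_e\in[0,1]$, the {\it $\beta$-thinning} of $\omega$ is $\omega_\beta=\{e\in\omega:U_e>\beta\}$.

\section{Nonamenable subgraphs of invariant percolations}

Call an invariant percolation $\omega$ {\it expanding} if there are $a>0$ and an invariantly coupled random subgraph $H\subset\omega$ such that $\P(o\in H)>0$ and every finite $S\subset V(H)$ has at least $a|S|$ boundary edges in $H$. By Theorems 3.2 and 3.9 of \cite{BLS}, $\omega$ is expanding if its marginals are close enough to 1, or if with positive probability it has a cluster with at least three ends. (In the second case, apply their theorem after conditioning on this invariant event.) The next lemma uses the method of the same paper.

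\begin{lemma}\label{l.exp}
Let $\omega$ be an invariant percolation.
\begin{enumerate}
\item[(i)] If $\omega$ is expanding, then there is $\gamma>0$ such that every invariantly coupled $\sigma\subset\omega$ with $\P(e\in\omega\setminus\sigma)\le\gamma$ for all $e$ is expanding.
\item[(ii)] If $\omega$ is not expanding, then an independent simple random walk almost surely spends a finite time in each cluster. If $\omega$ also percolates, then some ball meets three infinite clusters with positive probability.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $h>0$, and apply the following step repeatedly to the graph formed by $V$ and the open edges. Take an independent Bernoulli$(1/2)$ set of vertices, and delete those finite components $Q$ of the subgraph it induces that have fewer than $h|Q|$ boundary edges in the current graph. What remains in the limit has isoperimetric constant at least $h$; see the proof of \cite[Theorem 3.2]{BLS}. For a percolation that is not expanding, nothing remains, and the deleted sets form an invariant partition of $V$ into finite {\it cells}. Charge each open edge between two cells to the cell that was deleted first. By mass transport, the expected number of open edges at $o$ that leave the cell of $o$ is at most $2h$.

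(i) Suppose $\sigma$ is not expanding, and couple its cells invariantly with $H\subset\omega$. At least $a|Q\cap V(H)|$ edges of $H$ leave each cell $Q$. Mass transport gives $a\P(o\in H)\le 2h+2d\gamma$, which is false for small $h$ and $\gamma$.

(ii) Let $Q$ be the cell of $o$, and $X$ the walk from $o$. By mass transport,
$$\P(X_t\in Q)=\E\bigg[\frac1{|Q|}\sum_{x,y\in Q}\mathsf P^t(x,y)\bigg]\le\rho^t.$$
As $h\to0$, the probability that a fixed finite path is open but not contained in one cell tends to 0. Hence $\P(X_s\leftrightarrow X_{s+t})\le\rho^t$ for all $s,t\ge0$, and Borel--Cantelli gives the first claim. With probability at least $\P(|C|=\infty)$, the walk is in an infinite cluster at infinitely many times. On that event there are infinitely many infinite clusters, which gives the second claim.
\end{proof}

Opening a ball that meets three infinite clusters creates a cluster with at least three ends. So every uniformly insertion tolerant invariant percolation that percolates is expanding.

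\section{Expansion properties of locally exhaustible percolations}

For a finite $T\subset V$, let $C_T$ be the union of the clusters that meet $T$. In site percolation we first declare $T$ open, so that always $T\subset C_T$. We will work with the following disconnection estimate:
\begin{equation}\label{D}
\P\big(|C_T|<\infty\big)\le c^{-1}e^{-c|T|}\quad\text{for some $c>0$ and all finite }T\subset V. \tag{D}
\end{equation}
Our first lemma says that an insertion tolerant cluster is unlikely to pass near a fixed set many times and miss it.

\begin{lemma}\label{l.layer}
For all $\eps,\gamma>0$ and $R\ge1$ there is $c>0$ such that, for any $\eps$-insertion tolerant percolation (not necessarily invariant), any $\KK\subset V$, any finite $T$ and any $n\ge1$,
$$\P\big(|C_T|=n,\ C_T\cap\KK=\emptyset,\ |C_T\cap\KK^{+R}|\ge\gamma n\big)\le c^{-1}e^{-cn}.$$
\end{lemma}

\begin{proof}
Explore $C_T$ starting from $T$. Each query is aimed at a new neighbor of the current set, and adds it with conditional probability at least $\eps$. If $|C_T|=n$, there are at most $dn$ queries. The {\it level} of a vertex is its distance from $\KK$. Fix $\gamma'>0$. By Azuma's inequality, outside an event of exponentially small probability, the following holds for each $r<R$: among the first $dn$ queries, the number of successful ones aimed at level $r$ is at least $\eps$ times the number aimed at that level, minus $\gamma'n$.

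Suppose that this holds together with the event of the lemma, and let $n_r$ be the number of vertices of $C_T$ at level $r$. For $1\le r\le R$, these vertices have at least $n_r/d$ neighbors at level $r-1$. Each such neighbor belongs to $T$ or is the aim of a query. Hence
$$n_{r-1}\ge(\eps/d)\,n_r-\gamma'n.$$
Some $r\in[1,R]$ has $n_r\ge\gamma n/R$, so $n_0\ge(\eps/d)^R\gamma n/R-R\gamma'n$. For small $\gamma'$ this contradicts $n_0=0$.
\end{proof}

\begin{lemma}\label{l.findep}
Let $\sigma$ be finitely dependent and expanding, and let $\zeta$ be an independent Bernoulli percolation of positive density. Then $\sigma\cup\zeta$ satisfies \eqref{D}.
\end{lemma}

\begin{proof}
Let $R$ be the range of dependence, and $\KK$ the union of the infinite clusters of $\sigma$. For a finite set $S$, let $\Psi_S$ be the number of vertices at distance $R+2$ from $S$ that start an infinite $\sigma$-open path avoiding $S^{+(R+1)}$. By Menger's theorem, the subgraph $H\subset\sigma$ contains at least $a|S\cap V(H)|$ edge-disjoint infinite paths starting in $S$. Looking at their last exits from $S^{+(R+1)}$, we get $\E\Psi_S\ge(a/d)\P(o\in H)|S|$. Since $\Psi_S\le v_{R+2}|S|$, there is $\gamma>0$ with $\P(\Psi_S\ge\gamma|S|)\ge\gamma$ for all $S$.

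Take $C_T$ in $\sigma\cup\zeta$. The event $\{C_T=S\}$ is independent of $\Psi_S$, so
$$\gamma\,\P(|C_T|=n)\le\P\big(|C_T|=n,\ \Psi_{C_T}\ge\gamma n\big).$$
On the last event, $C_T$ misses $\KK$ but has at least $\gamma n/v_{R+2}$ vertices in $\KK^{+(R+2)}$. Apply Lemma~\ref{l.layer} conditionally on $\sigma$, and sum over $n\ge|T|$.
\end{proof}

The next two lemmas will also be used for the vacant set.

\begin{lemma}\label{l.near}
Assume \eqref{D}. There are $R$ and $A$, depending only on $G$ and $c$, such that with probability at least $1-Ae^{-n}$, every connected subset of $G$ with $n$ vertices that contains $o$ has at most $n/4$ vertices at distance more than $R$ from the infinite clusters.
\end{lemma}

\begin{proof}
There are at most $(ed)^n$ such connected sets, and each has at most $2^n$ subsets $U$ with $|U|\ge n/4$. If $U^{+R}$ meets no infinite cluster, then $C_T$ is finite for $T=U^{+(R-1)}$. By nonamenability, $|T|\ge(1+\iota)^{R-1}|U|$ for some $\iota=\iota(G)>0$. For large $R$, the union bound gives the claim.
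\end{proof}

The following is a version of Pete's argument from the appendix of \cite{CPP}.

\begin{lemma}\label{l.BA}
Let $\omega$ be invariant. If $\omega_\beta$ satisfies {\rm (B)} with the same $c$ for all small $\beta\ge0$, then $\omega$ satisfies {\rm (A)}.
\end{lemma}

\begin{proof}
Suppose that $\omega$ has an open connected set $S\ni o$ with $n$ vertices and at most $\gamma n$ open boundary edges. With conditional probability at least $(1-\beta)^n\beta^{\gamma n}$, the thinning keeps $S$ connected and cuts all these edges. So such a set exists with probability at most $c^{-1}e^{-cn}(1-\beta)^{-n}\beta^{-\gamma n}$. This is summable in $n$ if first $\beta$ and then $\gamma$ are chosen small. Borel--Cantelli and invariance give (A).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.fin}]
Let $\omega$ be $\eps$-insertion tolerant, and let $\beta<\delta$. Given the states and labels of all the other elements, $e$ belongs to $\omega_\beta\setminus\omega_\delta$ with probability at least $(\delta-\beta)\eps$. Conditioning also on $e\notin\omega_\delta$ only increases this probability. Therefore
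\begin{equation}\label{e.tol}
\text{given $\omega_\delta$, the percolation $\omega_\beta\supset\omega_\delta$ is $(\delta-\beta)\eps$-insertion tolerant.}
\end{equation}

We know that $\omega$ is expanding. By Lemma~\ref{l.exp}(i), we can choose a finitely dependent $\sigma\subset\omega$ and a $\delta>0$ such that $\sigma_{2\delta}$ is expanding. It is also finitely dependent. By \eqref{e.tol}, $\omega_\delta$ stochastically dominates the union of $\omega_{2\delta}\supset\sigma_{2\delta}$ with an independent Bernoulli$(\delta\eps)$ percolation. Hence $\omega_\delta$ satisfies \eqref{D}, by Lemma~\ref{l.findep}.

Let $\KK$ be the union of the infinite clusters of $\omega_\delta$, and let $C$ be the cluster of $o$ in $\omega_\beta$, where $0\le\beta\le\delta/2$. If $|C|=n$, then $C$ misses $\KK$. Outside the exceptional event of Lemma~\ref{l.near} for $\omega_\delta$, it also has at least $3n/4$ vertices in $\KK^{+R}$. By \eqref{e.tol}, Lemma~\ref{l.layer} applies conditionally on $\omega_\delta$, with $T=\{o\}$. This proves (B) uniformly in $\beta\in[0,\delta/2]$, and Lemma~\ref{l.BA} gives (A).
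\end{proof}

\section{Disconnection in the vacant set}

Let $X^x$ be a two-sided simple random walk with $X^x_0=x$. The interlacement measure $\nu$, on doubly infinite trajectories modulo time shift, is characterized by
\begin{equation}\label{e.palm}
\int\sum_{t:\,w_t=x}f(w_{t+\cdot})\,d\nu(w)=\E f(X^x)\qquad(x\in V,\ f\ge0).
\end{equation}
This is the measure of \cite{Tei} with edge weights $1/d$. For a measure $\mu$ on paths, write $\mu[S]$ for the mass of the paths that hit $S$. Let $e_S(x)=\P(X^x_t\notin S\text{ for all }t\ge1)$. Then $\nu[S]=\sum_{x\in S}e_S(x)$ is the capacity of $S$, and Dirichlet's principle gives $|S|/g\le\nu[S]\le|S|$. For a finitely supported $\theta:V\to[0,1]$, put $\theta(w)=\sum_t\theta(w_t)$. Ordering the $k$ times and using $\|\sum_{t\ge0}\mathsf P^t\|\le g$, we get
\begin{equation}\label{e.mom}
\int\theta(w)\,d\nu=\|\theta\|_1,\qquad\int\theta(w)^k\,d\nu\le k!\,g^{k-1}\|\theta\|_2^2\quad(k\ge2).
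\end{equation}

Fix $u>0$ such that $\VV^u$ percolates. To be able to use Lemma~\ref{l.BA}, we include a thinning from the start. Let $\lambda$ be the counting measure on one-vertex paths, let $\beta\in[0,1]$, and let $\eta$ be a Poisson process of paths with intensity
$$\mu=u\nu+\beta\lambda.$$
Its vacant set $\VV(\eta)$ is the $(1-e^{-\beta})$-thinning of $\VV^u$. We write $C=C(\eta)$ for the vacant cluster of $o$, and $L(x)$ for the total number of visits to $x$. We use the Harris--FKG inequality and the Mecke formula for Poisson processes \cite{LaP}. One consequence of the latter is that, for a finite set $B$ and a function $h\ge0$,
\begin{equation}\label{e.mecke}
\E\sum_\xi h(\eta-\xi)=e^{\mu[B]}\,\E h(\eta),
\end{equation}
where $\xi$ runs over all subcollections of the paths of $\eta$ that hit $B$.

\begin{lemma}\label{l.D}
There is $\beta_0>0$ such that $\VV(\eta)$ satisfies \eqref{D}, uniformly in $\beta\le\beta_0$.
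\end{lemma}

\begin{proof}
First take $\beta=0$, and suppose that $\VV^u$ is not expanding. By Lemma~\ref{l.exp}(ii), some ball $B$ meets three infinite clusters with positive probability. Let $\eta'$ be $\eta$ without the trajectories that hit $B$. It is independent of those trajectories, and its law is absolutely continuous with respect to that of $\eta$. By Lemma~\ref{l.exp}(ii) again, the finitely many removed trajectories meet the cluster of $B$ in $\VV(\eta')$ in a finite set. With positive probability, deleting this finite set leaves three infinite components. So $\VV^u$ has a cluster with at least three ends with positive probability, a contradiction.

By Lemma~\ref{l.exp}(i), $\VV(\eta)$ is expanding for some $\beta=\beta_0\in(0,1]$. By monotonicity, it suffices to treat this value. We use a functional modeled on Talagrand's convex distance \cite{Tal}. Fix finite sets $T\subset B$. For a measure $m$ on self-avoiding vacant paths that start in $T$ and stop on leaving $B$, let $|m|$ be its total mass and $\theta_m(x)$ the mass of the paths through $x$. Define
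$$Y(\eta)=\max\big\{|m|-\|\theta_m\|_2^2\ :\ \theta_m\le1\big\}\in[0,|T|].$$

To bound $\E Y$ from below, consider the electric current in the subgraph $H\subset\VV(\eta)$, with voltage 1 on $T$ and 0 outside $B$. Its strength $I$ equals its energy, and $I\ge (a^2/2d)|T\cap V(H)|$ by Cheeger's inequality. The current is acyclic and is at most 1 on each edge. So it decomposes into a measure $m$ on paths with $|m|=I$, $\theta_m\le d$ and $\|\theta_m\|_2^2\le2dI$. The measure $m/(4d)$ shows that $Y\ge I/(8d)$. Hence $\E Y\ge c|T|$, with $c>0$ independent of $T$ and $B$.

Now let $m$ be a maximizer and $\theta=\theta_m$. Scaling $m$ down cannot improve it, so $|m|\ge2\|\theta\|_2^2$, that is, $\|\theta\|_2^2\le Y$. Restricting $m$ to the paths that avoid $w$ gives
$$0\le Y(\eta)-Y(\eta+w)\le\theta(w).$$
Wu's inequality \cite{Wu} states that, for bounded $f$ and $D_wf=f(\eta+w)-f(\eta)$,
$$\E[fe^f]-\E[e^f]\log\E[e^f]\le\E\Big[e^f\int\big((D_wf-1)e^{D_wf}+1\big)\,d\mu(w)\Big].$$
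Take $f=-sY$ with $0<s\le1/(4g)$. The integrand is at most $s^2\theta(w)^2e^{s\theta(w)}$. By \eqref{e.mom}, the integral is at most $As^2\|\theta\|_2^2\le As^2Y$, where $A=A(u,g)$. Thus $\Lambda(s)=\log\E e^{-sY}$ satisfies $s\Lambda'-\Lambda\le-As^2\Lambda'$. This says that $(1+As)\Lambda(s)/s$ is nonincreasing, and its limit at 0 is $-\E Y$. Therefore
$$\P(Y=0)\le e^{\Lambda(s)}\le\exp\big(-s\,\E Y/(1+As)\big).$$
If $C_T$ is finite, then $Y=0$ for all large $B$. Letting $B\uparrow V$ proves \eqref{D}.
\end{proof}

From now on $\beta\le\beta_0$, and no constant depends on $\beta$. Call a vertex $x$ {\it good} if $B(x,R)$ meets an infinite vacant cluster and $\sum_{y\in B(x,R)}L(y)\le b$. We fix $R$ and $b$ according to the next lemma.

\begin{lemma}\label{l.good}
There are $R$ and $b$ such that the probability that $|C|=m$ and fewer than $m/2$ vertices of $C$ are good is $O(e^{-m})$.
\end{lemma}

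\begin{proof}
Take $R$ from Lemmas~\ref{l.near} and~\ref{l.D}. For a finite set $U$, let $\theta(y)=|U\cap B(y,R)|/v_R$, so that $\|\theta\|_2^2\le\|\theta\|_1=|U|$. By \eqref{e.mom} and the exponential formula for Poisson processes,
$$\E\exp\Big(\frac1{4g}\sum_{w\in\eta}\theta(w)\Big)\le e^{O(|U|)}.$$
If every $x\in U$ violates the condition on $L$, then $\sum_{w\in\eta}\theta(w)\ge b|U|/v_R$. For large $b$, the union bound from the proof of Lemma~\ref{l.near} therefore applies to this condition too.
\end{proof}

\section{Bottlenecks in a finite vacant cluster}

Let $\loss(w)=|C(\eta)|-|C(\eta+w)|$ when $C(\eta)$ is finite. In this section we show that few trajectories would cause a large loss.

We begin with bottlenecks that the walk can reach. Let $S\ni o$ be finite and connected. A vertex $y\in S\setminus\{o\}$ is an {\it $(a,K)$-neck} of $S$ if $e_S(y)\ge a$ and some component of $S\setminus\{y\}$ that does not contain $o$ has at least $K$ vertices.

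\begin{lemma}\label{l.neck}
For all $a,\gamma>0$ there are $K$ and $c>0$ such that, for all $m\ge1$,
$$\P\big(|C|=m,\ C\text{ has at least $\gamma m$ $(a,K)$-necks}\big)\le e^{-cm}.$$
\end{lemma}

\begin{proof}
Put $p=1-e^{-ua^2}$ and $\alpha=4(d+1)/\gamma$. Choose an integer $J$ so large that $q=(1-p^{2\alpha})^{J/2}$ satisfies $e\alpha Jq\le1/e$, and take $K\ge2J/\gamma$.

We explore $C$ by querying only whether vertices are vacant. If $S$ is the set found vacant so far, call an unqueried vertex $y$ {\it exposed} if $e_{S\cup\{y\}}(y)\ge a$. By \eqref{e.palm}, the trajectories that visit such a $y$ and avoid $S$ have $\nu$-mass at least $a^2$. Given that $S$ is vacant, $\eta$ is a Poisson process on the paths avoiding $S$, and the rest of the history is an increasing event. By Harris--FKG, any $k$ exposed vertices are therefore all occupied with conditional probability at least $p^k$. Note that a neck of $C$ is exposed until it is queried.

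A {\it trial} from a vertex $x$ is the following piece of exploration. At first only $x$ is active. A queried vertex stops being active, and if it is vacant, its unqueried neighbors become active. The trial has $J$ rounds. In each round we query non-exposed active vertices one by one while there are any, and then query all the active vertices at once, as a {\it batch}. The trial {\it succeeds} if it makes at most $\alpha J$ queries and each of its $J$ batches contains a vacant vertex. A successful trial has at least $J/2$ batches of size at most $2\alpha$, and each such batch is fully occupied with conditional probability at least $p^{2\alpha}$. So a trial succeeds with conditional probability at most $q$.

Given a finite set $I$ of positive integers, explore $C$ according to a fixed rule, with one change: if no trial is running and the number of the next query is in $I$, start a trial from the vertex about to be queried. The probability of seeing $|I|$ successful trials is at most $q^{|I|}$. Let $i=\lceil\gamma m/(4J)\rceil$. We claim that, on the event of the lemma, this happens for some $I\subset\{1,\dots,(d+1)m\}$ with $|I|=i$. The lemma then follows from
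$$\binom{(d+1)m}{i}q^i\le(e\alpha Jq)^i\le e^{-i}.$$

For each neck $y$, choose a component $W_y$ of $C\setminus\{y\}$ as in the definition. If a neck $y'$ lies in $W_y$, then $W_{y'}\subset W_y$, and we call $y'$ a descendant of $y$. If neither of two necks is a descendant of the other, their sets $W$ are disjoint. So the necks form a rooted forest with at most $m/K$ leaves. At most $Jm/K\le\gamma m/2$ necks have no descendant $J$ generations below them. Among the others, at least $\gamma m/(2J)$ have the same depth modulo $J$. For these necks the sets
$$R_y=W_y\setminus\bigcup\big\{W_{y'}:y'\text{ is $J$ generations below }y\big\}$$
are disjoint. Hence we can select $i$ of them with $|R_y|\le4J/\gamma$.

For each selected $y$, start a trial when a vertex of $W_y$ is first about to be queried. The vertex $y$ has already been queried, so this trial finds vacant vertices only in $W_y$. Necks are queried only in batches, and no vertex of $W_{y'}$ is active before $y'$ is queried. So a neck $J$ generations below $y$ is not queried before the last batch. Since $W_y$ is connected and contains such a neck, every batch contains a vertex of $W_y$. For the same reason, all vacant vertices found in the trial lie in $R_y$. Thus the trial makes at most $(d+1)|R_y|\le\alpha J$ queries, and it succeeds. Finally, $R_y$ meets $W_{y''}$ for another selected neck $y''$ only if $y''$ is an ancestor of $y$, so this trial does not make the first query in any such $W_{y''}$. The starting times of these $i$ trials form the required set $I$.
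\end{proof}

For $\tau\in(0,1/2]$ and $n\ge1$, define
$$F(\eta)=e^{\tau|C|}\1\{|C|\le n\},\qquad\la Q\ra=\E[FQ].$$
Our goal is to bound $\la|C|\ra$ uniformly in $n$ for some $\tau$. Call a random variable $Q$, which may depend on $n$, {\it $\gamma$-small} if there are $\tau_0>0$ and $A<\infty$ such that
$$\la Q\ra\le\gamma\la|C|\ra+A\qquad\text{for all }\tau\le\tau_0,\ n\ge1,\ \beta\le\beta_0.$$
Constants are $\gamma$-small for every $\gamma>0$. By Lemma~\ref{l.neck}, so is the number of $(a,K)$-necks, for a suitable $K=K(a,\gamma)$. We now reduce hidden bottlenecks to necks, by letting a trajectory dig its way to them.

\begin{lemma}\label{l.loss}
For every $\gamma>0$ there is $K$ such that $\nu(\loss>K)$ is $\gamma$-small.
\end{lemma}

\begin{proof}
Choose $\delta\in(0,1)$ and $r\ge1$ with $\delta+g\rho^r\le\gamma/2$. Put $a=\delta d^{-r}$ and $p=1-e^{-ua^2}$. We will take $K=rdK'$ with $K'$ large.

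Suppose that $C=S\ne\emptyset$, and parametrize each trajectory $w$ that hits $S$ so that its first visit is at time 0. The trajectories that hit $o$, or have $e_S(w_0)<\delta$, or visit $S$ at some time $t\ge r$, have total $\nu$-mass at most $1+(\delta+g\rho^r)|S|$. Consider any other $w$ with $\loss(w)>K$. Let $S_j$ be the component of $o$ in $S\setminus\{w_0,\dots,w_{j-1}\}$. There is a first $j<r$ with $|S_j\setminus S_{j+1}|>dK'$, and then $|S\setminus S_j|\le K$. A walk from $w_j$ can avoid $S_j$ by retracing $w$ to $w_0$ and then escaping from $S$. Hence $e_{S_j}(w_j)\ge a$, and $w_j$ is an $(a,K')$-neck of $S_j$.

Say that a path $\pi=(\pi_0,\dots,\pi_j)$ with $j<r$ {\it digs $S$ to $S'$} if the following hold: $\pi_0\in S$ and $e_S(\pi_0)\ge\delta$; the set $S'$ is the component of $o$ in $S\setminus\{\pi_0,\dots,\pi_{j-1}\}$; $|S\setminus S'|\le K$; and $\pi_j$ is an $(a,K')$-neck of $S'$. Each initial segment $\pi$ carries $\nu$-mass at most 1. So we have shown that
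\begin{equation}\label{e.dig}
\nu(\loss>K)\le1+\gamma|C|/2+\#\{\text{paths that dig }C\}.
\end{equation}

Fix $\pi$ and $S'$ such that $\pi$ digs some $S$ to $S'$. Let $\mathcal A$ be the event that $S'$ is vacant and that all its outside neighbors, except possibly $\pi_0,\dots,\pi_{j-1}$, are occupied. The disjoint events $\{C=S\}$, for all $S$ that $\pi$ digs to $S'$, are contained in $\mathcal A$. We claim that $\P(C=S')\ge p\,\P(\mathcal A)$. This is clear for $j=0$. For $j\ge1$, fix one such $S$. Consider the trajectories that first enter $S$ at $\pi_0$, follow $\pi$ to $\pi_{j-1}$, retrace it, and never return to $S$. They avoid $S'$, cover $\pi_0,\dots,\pi_{j-1}$, and have $\nu$-mass at least $a^2$. The claim follows from Harris--FKG, applied conditionally on $S'$ being vacant.

At most $d^r$ paths with fewer than $r$ steps end at a given neck. Summing over $\pi$ and $S'$ gives
$$\big\la\#\{\text{paths that dig }C\}\big\ra\le e^{\tau K}p^{-1}d^r\,\big\la\#\{(a,K')\text{-necks of }C\}\big\ra.$$
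For $\tau\le1/K$, the factor on the right is at most $ep^{-1}d^r$, which does not depend on $K'$. So \eqref{e.dig} and Lemma~\ref{l.neck} finish the proof.
\end{proof}

\section{Expansion properties of the vacant set}

When $|C(\eta)|\le n$, call $w\in\eta$ {\it pivotal} if $|C(\eta-w)|>n$. Let $N_\piv$ be the number of pivotal paths.

\begin{lemma}\label{l.piv}
$N_\piv$ is $\gamma$-small for every $\gamma>0$.
\end{lemma}

\begin{proof}
Let $\bar C=C^{+1}\cup\{o\}$, let $N$ be the number of paths of $\eta$ that hit $\bar C$, and put $Z=N-\mu[\bar C]$. Explore $\bar C$ one vertex at a time, now revealing all the paths through each vertex. Then $Z$ is the final value of a martingale whose increments are, given the past, centered Poisson variables with parameter at most $u+1$. If $|C|=m\ge1$, it takes at most $(d+1)m$ steps. By the Chernoff bound and Cauchy--Schwarz, $\E[Z;\,|C|=m,\,Z>\gamma m]$ decays exponentially in $m$. So $Z$ is $\gamma$-small for every $\gamma>0$.

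Every pivotal path hits $\bar C$. Also, a path $w$ hits $\bar C(\eta+w)$ if and only if it hits $\bar C(\eta)$, since if it misses either set then the two clusters coincide. The Mecke formula gives
$$\la N-N_\piv\ra=\E\int F(\eta+w)\,\1\{|C(\eta)|\le n,\ w\text{ hits }\bar C(\eta)\}\,d\mu(w)
=\Big\la\int_{w\text{ hits }\bar C}e^{-\tau\,\loss(w)}\,d\mu(w)\Big\ra.$$
Therefore, for any $K$,
$$\la N_\piv\ra=\la Z\ra+\Big\la\int\big(1-e^{-\tau\,\loss}\big)\,d\mu\Big\ra
\le\la Z\ra+\tau K(u+1)\la|C|\ra+\la\mu(\loss>K)\ra.$$
Let $S$ be the set of single vertices with loss greater than $K$. Then $\lambda(\loss>K)=|S|\le g\nu[S]\le g\nu(\loss>K)$, so $\mu(\loss>K)\le(u+g)\nu(\loss>K)$. Choose $K$ by Lemma~\ref{l.loss}, and then take $\tau$ small.
\end{proof}

It remains to exclude that a few pivotal trajectories guard the whole cluster. A {\it contact} is a pair $(w,t)$ with $w\in\eta$, $w_t\in C^{+R}$ and $L(w_t)\le b$. It is {\it $k$-late} if the same path has at least $k$ earlier contacts. To count late contacts, we send a new trajectory through one and exchange the two futures. This does not change the vacant set, but the contact becomes one of the last visits of its trajectory near the cluster.

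\begin{lemma}\label{l.late}
For every $\gamma>0$ there is $k\ge1$ such that the number of $k$-late contacts is $\gamma$-small.
\end{lemma}

\begin{proof}
Call a trajectory $z$ {\it gentle} if $\loss(z)\le K$ and $z$ visits $C^{+(R+K)}$ at most $M$ times. Call $x\in C^{+R}$ {\it fine} if an independent $X^x$ is gentle with probability at least $1/2$. Let $\theta$ be the indicator of $C^{+R}$. By \eqref{e.palm} and \eqref{e.mom}, for any $M'>0$, the number of vertices of $C^{+R}$ that are not fine is at most
$$2\int\theta(z)\1\{z\text{ is not gentle}\}\,d\nu(z)\le2M'\nu(\loss>K)+\frac{4gv_R}{M'}|C|+\frac{4gv_{R+K}}{M}|C|.$$
Each vertex carries at most $b$ contacts. Choosing first $M'$, then $K$ by Lemma~\ref{l.loss}, and then $M$, we make the number of contacts at such vertices $\gamma/2$-small. The event $|C|\le K$ contributes a bounded amount. So let $Q$ be the number of $k$-late contacts at fine vertices if $|C|>K$, and $Q=0$ otherwise. One-vertex paths have no late contacts, so the Mecke formula and \eqref{e.palm} give
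$$\la Q\ra\le2u\sum_{x\in V}\E\big[F(\eta+w)\,\1_{\mathcal E}\big].$$
Here $w$ and $z$ are independent copies of $X^x$, and $\mathcal E$ is the event that, in the configuration $\eta+w$, the cluster has more than $K$ vertices, $(w,0)$ is a $k$-late contact, and $z$ is gentle.

For any configuration, let $D=\{y\in C^{+(R+K)}:L(y)\le b+M\}$. On $\mathcal E$, the cluster of $\eta^+=\eta+w+z$ is nonempty and is obtained from $C(\eta+w)$ by removing at most $K$ vertices. Hence $F(\eta+w)\le e^{\tau K}F(\eta^+)$, all contacts of $\eta+w$ are located in $D(\eta^+)$, and $z$ visits $D(\eta^+)$ at most $M$ times.

Let $w'$ consist of the past of $w$ and the future of $z$, and let $z'$ consist of the past of $z$ and the future of $w$. These are again independent copies of $X^x$, and $\eta+w'+z'$ has the same function $L$ as $\eta^+$. On $\mathcal E$, the trajectory $w'$ visits $D(\eta^+)$ at least $k$ times, and time 0 is one of its last $M$ visits. The Mecke formula for pairs now gives
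$$\la Q\ra\le\frac{2e^{\tau K}}{u}\la Q'\ra,$$
where $Q'$ counts the quadruples $(w',t,z',s)$ such that $w',z'\in\eta$, $w'_t=z'_s$, the trajectory $w'$ visits $D$ at least $k$ times, and $t$ is one of its last $M$ visits to $D$. There are at most $(b+M)|D|/k$ choices for $w'$, then $M$ for $t$, and then $b+M$ for $(z',s)$. Thus $Q'\le M(b+M)^2v_{R+K}|C|/k$, and it suffices to take $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.ri}]
Let $\Pi$ be the number of contacts made by pivotal paths. It is at most $kN_\piv$ plus the number of $k$-late contacts. By Lemmas~\ref{l.late} and~\ref{l.piv}, $\Pi$ is $\gamma$-small for every $\gamma>0$.

Suppose that $|C|\le n$ and that $x\in C$ is good. Remove the paths that hit $B(x,R)$, one at a time. At the end the cluster of $o$ is infinite, so there is a last configuration $\eta-\xi$ in which it has at most $n$ vertices. We have $F(\eta-\xi)\ge F(\eta)$. In $\eta-\xi$, the next path to be removed is pivotal and has a contact in $B(x,R)$. By \eqref{e.mecke},
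$$\big\la\1\{x\in C\text{ is good}\}\big\ra\le e^{(u+1)v_R}\big\la\1\{\text{a pivotal path has a contact in }B(x,R)\}\big\ra.$$
Summing over $x$ and using Lemma~\ref{l.good}, we obtain
$$\la|C|\ra\le2v_Re^{(u+1)v_R}\la\Pi\ra+O(1),$$
uniformly in $\tau\le1/2$, $n$ and $\beta$. Since $\Pi$ is $\gamma$-small for every $\gamma$, there is $\tau>0$ with $\la|C|\ra\le\frac12\la|C|\ra+O(1)$. The left side is finite, so it is bounded uniformly in $n$ and $\beta$. Letting $n\to\infty$,
$$\sup_{\beta\le\beta_0}\E\big[|C|e^{\tau|C|};\ |C|<\infty\big]<\infty.$$
This proves (B), and Lemma~\ref{l.BA} gives (A).

For analyticity, take $\beta=0$. For $u'>0$, changing the intensity of the trajectories that hit $\bar C$ gives
$$\P_{u'}(|C|<\infty)=\E_u\big[(u'/u)^Ne^{(u-u')\nu[\bar C]};\ |C|<\infty\big].$$
Recall that $N=Z+u\nu[\bar C]$. By (B), the martingale in the proof of Lemma~\ref{l.piv} and Cauchy--Schwarz, $\E_u[e^{s(N+|\bar C|)};\,|C|<\infty]$ is finite for small $s>0$. Hence the right side is holomorphic in $u'$ in a complex neighborhood of $u$.
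\end{proof}

\section{Construction of a factor of iid counterexample}

As in \cite{PT}, we attach large traps to an infinite cluster by short paths. Here the traps are placed independently.

\begin{proof}[Proof of Proposition~\ref{p.counter}]
For each $r\ge r_0$, make each vertex an {\it $r$-center} independently with probability $p_r=d^{-5r}$. The {\it shell} of an $r$-center $x$ consists of the edges inside $B(x,2r)$ that are not inside $B(x,r)$. Let $\omega$ be the set of edges that lie in no shell. It is a decreasing equivariant function of independent variables, hence a positively associated factor of iid. After a noise of strength $\eps>0$, it has the law of $\omega'=(\omega\setminus\zeta^-)\cup\zeta^+$, where $\zeta^+$ and $\zeta^-$ are independent Bernoulli percolations of densities $\eps$ and $\eps/(1-\eps)$. For large $r_0$ and small $\eps\le d^{-3}$, the marginals of $\omega\setminus\zeta^-$ are close to 1. So it is expanding, with some subgraph $H$.

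Let $\sigma_r\supset H$ be $\omega\setminus\zeta^-$ computed without the $r$-centers. Balls in $H$ grow at a uniform exponential rate. So, on $\{o\in H\}$, the following $\sigma_r$-measurable event holds for some $c>0$ and all large $r$. There are at least $e^{cr^2}$ vertices $x_i$ with disjoint balls $B(x_i,2r)$, each within $\sigma_r$-distance $r^2$ of $o$, and each with at least $e^{cr}$ vertices within $\sigma_r$-distance $r$. Condition on such a $\sigma_r$ and fix these vertices. Let $\pi_i$ be a shortest $\sigma_r$-path from $o$ to $B(x_i,2r)$, and let $\pi_i'$ be a geodesic of $G$ from its endpoint to $x_i$.

Call $i$ {\it lucky} if $x_i$ is an $r$-center, $\pi_i'\subset\zeta^+$, and at most $r^2$ vertices at distance $2r$ from $x_i$ are joined to $\pi_i'\cup B(x_i,r)$ by $\zeta^+$ inside $B(x_i,2r)$. Given the first two conditions, counting paths shows that the expected number of such vertices is $O(r)$. So the indices are lucky independently, each with probability $e^{-O(r)}$, and the probability that none is lucky is summable in $r$.

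Given that $i$ is the first lucky index, any vertex other than $x_i$ is an $r$-center with probability at most $p_r$. So the probability that the shell of another $r$-center touches $\pi_i\cup B(x_i,r)$ is at most $(r^2+1+v_r)v_{2r}p_r$, which is also summable. If no such shell exists, take the union of $\pi_i$ and the $\omega'$-cluster of $x_i$ inside $B(x_i,2r)$. This is an open connected set containing $o$, with at least $e^{cr}$ vertices and at most $d(2r^2+1)$ open boundary edges. By Borel--Cantelli, almost surely on $\{o\in H\}$ the cluster of $o$ is infinite and has no anchored expansion. Since (B) implies (A) for independent perturbations of invariant percolations (see \cite{CPP,Pet} and the introduction of \cite{PT}), property (B) fails as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLS} I. Benjamini, R. Lyons and O. Schramm. Percolation perturbations in potential theory and random walks. In: {\it Random walks and discrete potential theory (Cortona, 1997)}, Cambridge Univ. Press, 1999, pp. 56--84.

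\bibitem{CPP} D. Chen and Y. Peres, with an appendix by G. Pete. Anchored expansion, percolation and speed. {\it Ann. Probab.} {\bf 32} (2004), 2978--2995.

\bibitem{DERST} S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov and V. Tassion. Supercritical sharpness of percolation. {\tt arXiv:2603.03257}

\bibitem{DLRSV} S. Diskin, L. Lichev, R. Ramanan Radhakrishnan, B. Sudakov and L. Verhoeven. Anchored isoperimetry in percolation. {\tt arXiv:2610.38941}

\bibitem{DGRST} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo and A. Teixeira. Phase transition for the vacant set of random walk and random interlacements. {\tt arXiv:2308.07919}

\bibitem{GRS} S. Goswami, P.-F. Rodriguez and Y. Shulzhenko. Strong local uniqueness for the vacant set of random interlacements. {\tt arXiv:2503.14497}

\bibitem{HJL} O. H\"aggstr\"om, J. Jonasson and R. Lyons. Coupling and Bernoullicity in random-cluster and Potts models. {\it Bernoulli} {\bf 8} (2002), 275--294.

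\bibitem{HH} J. Hermon and T. Hutchcroft. Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution. {\it Invent. Math.} {\bf 224} (2021), 445--486.

\bibitem{Hut} T. Hutchcroft. Transience and anchored isoperimetric dimension of supercritical percolation clusters. {\it Electron. J. Probab.} {\bf 28} (2023).

\bibitem{LaP} G. Last and M. Penrose. {\it Lectures on the Poisson Process.} Cambridge Univ. Press, 2018.

\bibitem{LP} R. Lyons and Y. Peres. {\it Probability on Trees and Networks.} Cambridge Univ. Press, 2016.

\bibitem{Pet} G. Pete. A note on percolation on $\mathbb{Z}^d$: isoperimetric profile via exponential cluster repulsion. {\it Electron. Commun. Probab.} {\bf 13} (2008), 377--392.

\bibitem{PT} G. Pete and \'A. Tim\'ar. Finite-energy infinite clusters without anchored expansion. {\tt arXiv:2011.01377}

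\bibitem{Sz} A.-S. Sznitman. Vacant set of random interlacements and percolation. {\it Ann. of Math. (2)} {\bf 171} (2010), 2039--2087.

\bibitem{Tal} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. {\it Publ. Math. IH\'ES} {\bf 81} (1995), 73--205.

\bibitem{Tei} A. Teixeira. Interlacement percolation on transient weighted graphs. {\it Electron. J. Probab.} {\bf 14} (2009). {\tt arXiv:0907.0316}

\bibitem{Virag} B. Vir\'ag. Anchored expansion and random walk. {\it Geom. Funct. Anal.} {\bf 10} (2000), 1588--1605.

\bibitem{Wu} L. Wu. A new modified logarithmic Sobolev inequality for Poisson point processes and several applications. {\it Probab. Theory Related Fields} {\bf 118} (2000), 427--438.

\end{thebibliography}
\end{document}
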